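\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ce}{\mathcal E}
\newcommand{\ch}{\mathcal H}
\newcommand{\ci}{\mathcal I}
\newcommand{\cm}{\mathcal M}
\newcommand{\cn}{\mathcal N}
\newcommand{\cq}{\mathcal Q}
\newcommand{\crr}{\mathcal R}
\newcommand{\cv}{\mathcal V}
\newcommand{\bB}{\mathbf B}
\newcommand{\bM}{\mathbf M}
\newcommand{\bR}{\mathbf R}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

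\title[NLS with localized Gaussian data]{Nonlinear Schr\"odinger equations with localized Gaussian data of negative regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Schr\"odinger equation on $\R^d$ with a nonlinearity of odd degree $p$, started from a spatially localized Gaussian distribution of regularity $s$. We prove almost sure local well-posedness, without renormalization, in the whole range $s>-\frac1{p-1}$ predicted by probabilistic scaling. At the threshold, the first Picard iterate diverges. For the cubic equation in dimension $d\geq3$, a Wick renormalization allows us to reach the threshold and to cross it, which covers the localized Gaussian free field in dimension three. If the equation is defocusing and at most energy-critical, the solutions are global and scatter. The proofs rest on the local regularization effect of the Schr\"odinger group.
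\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{General introduction}
This paper is concerned with the Cauchy problem
\begin{equation}\label{nls}
i\partial_tu+\Delta u=\mu|u|^{p-1}u\,,\qquad u(0)=\phi\,,\qquad t\geq0,\ x\in\R^d\,,
\end{equation}
where $\mu=\pm1$, $p\geq3$ is odd, and
$$\phi=\sum_{k\in\Z^d}g_kf_k\,,\qquad f_k(x)=e^{ik\cdot x}\chi_k(x)\,.$$
The $g_k$ are independent standard complex Gaussian variables, and we assume that
\begin{equation}\label{data}\tag{$\mathbf D_s$}
\text{the family }\big(\jb k^{s+\frac d2}\chi_k\big)_{k\in\Z^d}\text{ is bounded in }\mathcal S(\R^d)\,.
\end{equation}
Thus $\phi\in H^{s'}$ almost surely for $s'<s$, and in general $\phi\notin H^s$. We have two examples in mind.

\smallskip\noindent
$\bullet$ The field $\phi=\rho\sum_kg_k\jb k^{-s-d/2}e^{ik\cdot x}$, with $\rho$ a test function. For $s=1-\frac d2$, this is a localized Gaussian free field.

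\smallskip\noindent
$\bullet$ The Wiener randomization $\sum_kg_k\psi(D-k)f$, with $\psi\in C_c^\infty$, of a compactly supported distribution $f$ such that $|\hat f(\xi)|\lesssim\jb\xi^{-s-d/2}$.

\smallskip
We assume throughout that $(d,p)\neq(1,3)$, that is, $p\geq1+\frac4d$. In the excluded case, the deterministic theory of \cite{Gr} already covers $s>-\frac12$. In informal terms, we obtain the following.

\begin{theorem}
$(i)$ \textbf{Regular case.} If $s>-\frac1{p-1}$, then \eqref{nls} is almost surely locally well-posed.

\smallskip\noindent
$(ii)$ \textbf{Rough case.} Let $p=3$ and $d\geq3$. There is $\delta_d>0$ such that, for $-\frac12-\delta_d<s\leq-\frac12$, the Wick renormalized equation is almost surely locally well-posed.

\smallskip\noindent
$(iii)$ In both cases, if $\mu=1$ and $(d-2)(p-1)\leq4$, the solution is almost surely global and scatters.
\end{theorem}

The precise statements are Theorems \ref{thm:local} and \ref{thm:global}.

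\medskip
The random data theory of \eqref{nls} goes back to Bourgain \cite{Bou}. On the torus, Deng, Nahmod and Yue \cite{DNY} solved the renormalized equation for all $s$ above the \emph{probabilistic scaling} exponent $-\frac1{p-1}$. For the cubic equation, the three-dimensional free field is critical in this sense. For progress past this exponent on the ball, see \cite{BCST}.

On $\R^d$, the study of Wiener randomized data was initiated by B\'enyi, Oh and Pocovnicu \cite{BOP} and continued in \cite{PW,DLM,Sp,SSW,Cam,CFU}, among others. These works require $s\geq0$, and those which prove scattering for large data also require $f$ to be radial. Other results rely on a finer randomization that gives the linear evolution additional regularity \cite{SSW2}, or on Hermite expansions which lie in or just below $L^2$ \cite{BTT,PRT}. For the cubic equation, Casteras, F\"oldes and Uraltsev \cite{CFU} reach $s>\max(\frac{d-3}4,\frac{d-4}2)$. They point out that probabilistic scaling suggests the endpoint $-\frac12$ in every dimension, and that the renormalization expected for $s<0$ is not understood on $\R^d$. We answer both questions for the localized fields \eqref{data}: the equation needs no renormalization above $-\frac12$, and with a Wick counterterm it remains well-posed at and below $-\frac12$.

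\medskip
Our starting point is an idea of Deya, Schaeffer and Thomann \cite{DST}. They study a quadratic equation with additive fractional noise, in which the nonlinearity carries a spatial cut-off. Thanks to the cut-off, the local smoothing effect of \cite{CS} gains $\kappa\leq\frac12$ derivatives in $L^{1/\kappa}_t$. They spend this gain on products with random distributions, and treat the remaining singular term by Wick renormalization. Observe that $\kappa=\frac1{p-1}$ gives exactly the exponent above. Here the localization is carried by the data rather than by the equation. Our main task is to show that all the nonlinear iterates inherit it, along with the resulting gain.

\subsection{Step 1: The linear solution}
Set $S_t=e^{it\Delta}$, $\ci F(t)=-i\mu\int_0^tS_{t-t'}F(t')\,dt'$, $z=S_t\phi$ and $z_k=S_tf_k$. By Galilean invariance,
\begin{equation}\label{sigma}
\si(t,x):=\E|z(t,x)|^2=\sum_k|(S_t\chi_k)(x-2tk)|^2\,.
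\end{equation}
At time $t$, only $O(t^{-d})$ of these wave packets overlap. As we will see, this gives $\si\lesssim t^{-2\beta}$ whenever $\max(0,-s)<\beta<\frac d2$. The distribution $\phi$ therefore becomes a function at once, and $\|z(t)\|_{L^\infty}^{p-1}$ is integrable at $t=0$ if $s>-\frac1{p-1}$.

Let $\phi^n$, $z^n$ and $\si^n$ be obtained by keeping the indices $|k|\leq2^n$. The next result explains why the threshold cannot be crossed by a plain iteration.

\begin{proposition}\label{prop:div}
Let $s\leq-\frac1{p-1}$ and $\chi_k=\jb k^{-s-d/2}\rho$, with $\rho\neq0$. For every $t>0$, the modulus of $\jb{\ci(|z^n|^{p-1}z^n)(t),S_t\rho}$ tends to infinity in probability.
\end{proposition}

\subsection{Step 2: Interpretation of the equation}
We study $i\partial_tu+\Delta u=\mu\cn(u)$ in two situations. In the \emph{regular case},
\begin{equation}\label{H1}\tag{\textbf{H1}}
s>-\tfrac1{p-1}\,,\qquad\cn(u):=|u|^{p-1}u\,.
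\end{equation}
In the \emph{rough case}, with $\delta_d>0$ a small constant depending only on $d$,
\begin{equation}\label{H2}\tag{\textbf{H2}}
p=3\,,\quad d\geq3\,,\quad-\tfrac12-\delta_d<s\leq-\tfrac12\,,\qquad\cn(u):=(|u|^2-2\si)u\,.
\end{equation}
The \emph{truncated problem} is obtained by replacing $(\phi,\si)$ with $(\phi^n,\si^n)$. We denote its maximal smooth solution by $u^n$.

Local regularity will be measured with
$$J:=x+2it\nabla=S_t\,x\,S_{-t}=e^{i|x|^2/4t}(2it\nabla)e^{-i|x|^2/4t}\,,\qquad|u|_r:=\sum_{|\gamma|\leq d}\|J^\gamma u(t)\|_{L^r}\,.$$
Fix $L:=2dp+2$.

\begin{definition}\label{def:app}
Let $\Xi\geq1$ and $T_0\in(0,1]$. A function $U$, with error $e:=(i\partial_t+\Delta)U-\mu\cn(U)$, is a $(\Xi,T_0)$-approximate solution if, for $0<t'\leq t\leq T_0$,
\begin{gather}
t\,|U|_\infty+t^2\|\si(t)\|_{W^{d,\infty}}+t^{-2L}|e|_2\leq\Xi\,,\label{app1}\\
\|\mathcal U(t,t')\|_{L^2\to L^2}\leq\Xi/t'\,.\label{app2}
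\end{gather}
Here $\mathcal U$ is the real-linear propagator of $(i\partial_t+\Delta)h=\mu\cn'(U)h$.
\end{definition}

All the probabilistic work goes into the following statement.

\begin{proposition}\label{prop:sto}
Assume \eqref{data} and either \eqref{H1} or \eqref{H2}, and let $s'<\min(s,0)$. Almost surely, there are $\Xi$, $T_0$ and $(\Xi,T_0)$-approximate solutions $U^n$ of the truncated problems and $U$ of the full problem, such that:

\smallskip\noindent
$(i)$ $U^n\in C([0,1];\mathcal S)$, $U^n(0)=\phi^n$, and $U^n\to U$ in $C([0,1];H^{s'})$;

\smallskip\noindent
$(ii)$ $(U^n,\si^n,e^n)\to(U,\si,e)$, uniformly in $t$, for the weighted norms in \eqref{app1};

\smallskip\noindent
$(iii)$ every $J^\gamma U$ is bounded in $L^4\cap L^\infty$ on compact subsets of $(0,1]$.
\end{proposition}

\subsection{Step 3: Well-posedness results}

\begin{theorem}[\textbf{Local well-posedness}]\label{thm:local}
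In the setting of Proposition \ref{prop:sto}, there is almost surely a time $T>0$ with the following properties.

\smallskip\noindent
$(i)$ The equation $i\partial_tu+\Delta u=\mu\cn(u)$ has a unique solution on $(0,T]$ such that $\sup_tt^{-L}|u-U|_2<\infty$. This solution is a bounded function for each $t>0$, belongs to $C([0,T];H^{s'})$, and satisfies $u(0)=\phi$.

\smallskip\noindent
$(ii)$ All the smooth solutions $u^n$ exist on $[0,T]$, and $u^n\to u$ in $C([0,T];H^{s'})$.
\end{theorem}

\begin{theorem}[\textbf{Global existence and scattering}]\label{thm:global}
Assume in addition that $\mu=1$ and $(d-2)(p-1)\leq4$. Almost surely, $u$ extends to a solution in $C([0,\infty);H^{s'})$, and there is $u_+\in H^{s'}$ such that $\|u(t)-S_tu_+\|_{L^2}\to0$ as $t\to\infty$.
\end{theorem}

No smallness or symmetry is assumed. For instance, the defocusing Wick cubic equation on $\R^3$, started from a localized free field, has a global solution which scatters.

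\begin{remark}
Let us state the limits of these results. Condition \eqref{data} is stronger than a Sobolev bound, and we make no claim about the Wiener randomization of an arbitrary element of $H^s$. Proposition \ref{prop:div} concerns the first Picard iterate only. The constant $\delta_d$ is small, and we do not identify the optimal threshold for the Wick equation. Finally, the method does not apply on a torus.
\end{remark}

\begin{remark}
Several of our tools come from elsewhere. Bounding Picard trees with the Gaussian Poincar\'e inequality is an idea from parabolic equations \cite{LOTT,CM}. The random operator bound of Lemma \ref{lem:R} is of the type introduced in \cite{Bou,DNY}, and \eqref{B1} is a variant of the density estimates of \cite{CHP}. The cancellation in Lemma \ref{lem:cancel} plays a role comparable to that of irregular chains in \cite{DH}. Section \ref{sec:global} follows the energy arguments of \cite{BT,DSS} and the perturbation scheme of \cite{TVZ}.
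\end{remark}

\subsection{Notations}
We write $\|\cdot\|_r$ for the norm of $L^r(\R^d)$, and $\ch:=1+|x|^2-\Delta$. The Hermite functions $\varphi_\nu$ satisfy $\ch\varphi_\nu=\la_\nu\varphi_\nu$, with $\sum_\nu\la_\nu^{-2d}<\infty$. The letter $N\geq1$ denotes a dyadic number, and $I_N:=(\frac1{2N},\frac1N]$.

For a nonnegative random process, $X\prec t^\la$ means that $\|X(t)\|_{L^P(\Omega)}\lesssim_{P,\ep}t^{\la-\ep}$ on $(0,1]$, for all $P<\infty$ and $\ep>0$. The notation $X\prec N^{-\la}$ is understood in the same way.

\subsection{Outline of the study}
Section \ref{sec:sto} contains the proofs of Propositions \ref{prop:sto} and \ref{prop:div}. Theorems \ref{thm:local} and \ref{thm:global} are then deduced by deterministic arguments in Sections \ref{sec:local} and \ref{sec:global}. Two technical lemmas are proved in the appendix.

\section{Stochastic constructions}\label{sec:sto}

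Choose $\beta$ with $\max(0,-s)<\beta<-s'$. Under \eqref{H1} we require $\beta<\frac1{p-1}$, and under \eqref{H2} we require $\beta=\frac12+\delta$ with $0<\delta<\delta_d$. Define $q$ by $\frac dq=\frac d2-\beta$, so that $2<q\leq4$, and pick $\alpha\in(\frac dq,\frac d2+s)$.

Until Section \ref{sec:limit}, \emph{only finitely many $\chi_k$ are nonzero, and constants depend on $(\chi_k)$ only through Schwartz bounds on $(\jb k^\alpha\chi_k)$}. The Gram matrix of $(\jb k^\alpha f_k)$ decays rapidly off the diagonal, which gives the Bessel inequality
\begin{equation}\label{bessel}
\sum_k\jb k^{2\alpha}|\jb{h,f_k}|^2\lesssim\|h\|_2^2\,.
\end{equation}

\subsection{Preliminary estimates}
A \emph{field} is a polynomial in the $g_k,\bar g_k$ with coefficients in $\mathcal S(\R^d)$. Constants may depend on its degree. By hypercontractivity, all the moments of a Hilbert norm of a field are comparable.

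The \emph{charge} of a monomial $g_{k_1}\cdots g_{k_i}\bar g_{l_1}\cdots\bar g_{l_j}$ is $k_1+\dots+k_i-l_1-\dots-l_j$. Monomials of different charges are orthogonal, since the law of $(g_k)$ is invariant under $g_k\mapsto e^{ik\cdot y}g_k$. We write $F=\sum_ke^{ik\cdot x}F_k$, where the $k$-th term collects the monomials of charge $k$, and set
$$[F]_{a,m}:=\big\|(\E\|\ch^mF_k\|_2^2)^{1/2}\big\|_{\ell^a_k}\,.$$
These norms are log-convex in $(\frac1a,m)$. By orthogonality and H\"older's inequality, for $m$ large,
\begin{equation}\label{Hs}
\E\|F\|_{H^{s'}}^2\lesssim\sum_k\jb k^{2s'}\E\|\ch^mF_k\|_2^2\lesssim[F]_{q,m}^2\,.
\end{equation}

Let $Z$ be the operator which acts as $-i\nabla$ on each $F_k$. It is the difference of $-i\nabla$ and the charge, so it commutes with $S_t$. Every component $X$ of $J$ or $Z$ satisfies
\begin{equation}\label{leibniz}
X(u_1\bar u_2u_3)=(Xu_1)\bar u_2u_3-u_1\overline{Xu_2}\,u_3+u_1\bar u_2\,Xu_3\,.
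\end{equation}
The analogous rule holds for $u_1\bar u_2\cdots u_p$, and for $u_1\Pi(\bar u_2u_3)$ if $\Pi$ is a Fourier multiplier. A \emph{word} $\Gamma$ is a finite product of components of $J$ and $Z$.

Here is the form of local regularization that we use.

\begin{lemma}\label{lem:reg}
Let $2\leq a<\infty$, $a\leq r\leq\infty$, and let $\Gamma$ be a word. There is $m$ such that, for all $P<\infty$, $\ep>0$ and $0<t\leq1$,
$$\|\Gamma S_tF\|_{L^P(\Omega;L^r)}\lesssim t^{-(\frac d2-\frac da)-\ep}[F]_{a,m}\,.$$
\end{lemma}

\begin{proof}
Since $J$ and $Z$ act on the $F_k$ as $x$ and $-i\nabla$, we may take $\Gamma=1$. Put $n_k=\E\|\ch^mF_k\|_2^2$ and $\omega_k(x)=\jb{x-2tk}^{-2d}$, so that $\sum_k\omega_k\lesssim t^{-d}$. By orthogonality, Galilean invariance and H\"older's inequality,
$$\E|S_tF(x)|^2=\sum_k\E|S_tF_k(x-2tk)|^2\lesssim\sum_kn_k\omega_k\lesssim t^{-d(1-\frac2a)}\Big(\sum_kn_k^{a/2}\omega_k\Big)^{2/a}.$$
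The last factor is $O([F]_{a,m}^2)$ in $L^{a/2}\cap L^\infty$. Hypercontractivity and Minkowski's inequality give the result for $r<\infty$. For $r=\infty$, use the rescaled Sobolev inequality $\|u\|_\infty\lesssim t^{-d/r'}(\|u\|_{r'}+\|Ju\|_{r'})$ with $r'$ large.
\end{proof}

With $a=q$, and the same computation applied to \eqref{sigma}, we get
\begin{equation}\label{z}
\|\Gamma z\|_r\prec t^{-\beta}\,,\qquad\|\partial_x^\gamma\si\|_{r/2}\lesssim t^{-2\beta}\qquad(4\leq r\leq\infty)\,.
\end{equation}

We call a time-dependent field $u=S_tH(t)$ \emph{tame} if $[\partial_tH]_{2,m}\prec t^{-2}$ for all $m$.

\begin{lemma}\label{lem:tame}
$(i)$ If $\|\Gamma u_j\|_{2p}\prec t^{-\beta}$ for all words, then $\ci(u_1\bar u_2\cdots u_p)$ is tame. For $p=3$, so are $\ci(\si u_1)$ and $\ci(u_1\Pi_t(\bar u_2u_3))$, if the $\Pi_t$ are convolutions with Schwartz kernels bounded in $L^1$.

\smallskip\noindent
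$(ii)$ Let $u$ be tame and $r\geq2$. If $\|\Gamma u\|_r\prec t^\la$ for all words, then $\sup_{t\leq1}t^{\ep-\la}\|\Gamma u\|_r$ has bounded moments of all orders, for each $\ep>0$. The same implication holds for $\|u\|_{H^{s'}}$.

\smallskip\noindent
$(iii)$ If $u$ is tame and $\|u\|_2\prec t^\la$ with $\la>0$, then $\|\Gamma u\|_r\prec t^\la$ for all words and all $r\in[2,\infty]$.
\end{lemma}

\begin{proof}
$(i)$ By orthogonality, $[S_{-t}F]_{2,m}$ is bounded by finitely many norms $\|\Gamma F\|_{L^2(\Omega\times\R^d)}$. Now use \eqref{leibniz}, \eqref{z}, H\"older's inequality and $p\beta<2$.

$(ii)$ We have $\|S_tH\|_r=c\,t^{d/r-d/2}\|\mathcal F(e^{i|x|^2/4t}H)\|_r$. Hence $X=\|u\|_r$ satisfies
$$|X'|\lesssim t^{-1}\|u\|_r+t^{-2}\|J\cdot Ju\|_r+\|S_t\partial_tH\|_r\prec t^{-C}$$
for some $C$, by Lemma \ref{lem:reg}. The same is true of $\|\Gamma u\|_r$ and $\|u\|_{H^{s'}}$. We conclude from
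$$\sup_{I_N}X^P\leq2N\int_{I_N}X^P+P\int_{I_N}X^{P-1}|X'|\,,$$
taking $P$ large and summing over $N$.

$(iii)$ The increment $Y=H(t)-H(t/2)$ satisfies $[Y]_{2,0}\prec t^\la$ and $[Y]_{2,m'}\prec t^{-1}$ for every $m'$. Interpolating with $m'$ large gives $[Y]_{2,m}\prec t^\la$ for every $m$. Sum the increments and apply Lemma \ref{lem:reg} with $a=2$.
\end{proof}

\subsection{The regular case}\label{sec:regular}
Assume \eqref{H1} and put $\kappa:=1-(p-1)\beta>0$. To a $p$-ary tree $\tau$ with $|\tau|$ internal nodes we attach a field $u_\tau$. A leaf gives $z$, and a tree whose root has subtrees $\tau_1,\dots,\tau_p$ gives $\ci(u_{\tau_1}\bar u_{\tau_2}\cdots u_{\tau_p})$. We allow the $j$-th leaf to carry its own family $f_k^j=e^{ik\cdot x}\chi_k^j$, with the same variables $g_k$. By \eqref{leibniz}, $\Gamma u_\tau$ is then a finite linear combination of fields attached to the same tree.

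\begin{proposition}\label{prop:tree}
For all $\tau$, $m$, $\Gamma$ and $r\geq4$, one has $[S_{-t}u_\tau]_{q,m}\prec t^{\kappa|\tau|}$ and $\|\Gamma u_\tau\|_r\prec t^{\kappa|\tau|-\beta}$.
\end{proposition}

\begin{proof}
The second bound follows from the first one and Lemma \ref{lem:reg}. We prove the first by induction on $|\tau|$. For a leaf, it holds because $q\alpha>d$.

Let $F=S_{-t}u_\tau(t)$. Let $\mathcal L_jh$ be obtained from $F$ by replacing the initial datum at the $j$-th leaf with $h\in L^2$. Along the path from this leaf to the root, we estimate the factor containing $h$ in $L^2$ and the other $p-1$ factors in $L^\infty$. The latter are attached to smaller trees $\tau'$. By induction, each node of the path contributes
$$\int_0^t\prod_{\tau'}\|u_{\tau'}\|_\infty\prec t^{\kappa(1+\sum|\tau'|)}\,.$$
Hence $\|\mathcal L_j\|_{L^2\to L^2}\prec t^{\kappa|\tau|}$.

The field $F$ is odd in $g$, so it is centered. The orthogonality of charges and the Gaussian Poincar\'e inequality $\mathrm{Var}(X)\lesssim\E|\nabla_gX|^2$ give
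$$\E|\jb{F_k,\varphi_\nu}|^2\leq\E|\jb{F,e^{ik\cdot x}\varphi_\nu}|^2\lesssim\sum_lA_{kl}\jb l^{-2\alpha}\,,\quad A_{kl}:=\sum_j\jb l^{2\alpha}\E|\jb{\mathcal L_jf_l^j,e^{ik\cdot x}\varphi_\nu}|^2\,.$$
Both $\sum_lA_{kl}$ and $\sum_kA_{kl}$ are $O(t^{2\kappa|\tau|-\ep}\la_\nu^{2d})$. For the first sum, this follows from \eqref{bessel}. For the second, it follows from Parseval's identity, which gives
$$\sum_k|\jb{h,e^{ik\cdot x}\varphi_\nu}|^2\lesssim\|\jb x^d\varphi_\nu\|_\infty^2\|h\|_2^2\lesssim\la_\nu^{2d}\|h\|_2^2\,.$$
By Schur's test, the norm of $A$ on $\ell^{q/2}$ obeys the same bound. Multiplying by $\la_\nu^{-4d}$ and summing over $\nu$, we get $[F]_{q,-2d}\prec t^{\kappa|\tau|}$. This bound, applied to the fields $\Gamma u_\tau$, yields the claim for every $m$.
\end{proof}

Define $U:=\sum_{|\tau|\leq n_*}u_\tau$, with the same family at all the leaves. Its error $e$ is a finite sum of products $\pm u_{\tau_1}\bar u_{\tau_2}\cdots u_{\tau_p}$ with $\sum|\tau_i|\geq n_*$. Fix $n_*$ such that $\kappa n_*-p\beta>2L$. By Lemma \ref{lem:tame} and \eqref{Hs}, for $\ep$ small and $r\geq4$, the variables
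\begin{equation}\label{list}
\sup_tt^{\beta+\ep}\|J^\gamma U\|_r\,,\qquad\sup_t\|U\|_{H^{s'}}\,,\qquad\sup_tt^{-2L}|e|_2
\end{equation}
have bounded moments. Gronwall's lemma gives $\|\mathcal U(t,t')\|\leq\exp(p\int_0^1\|U\|_\infty^{p-1})$. So $U$ is an approximate solution, with $T_0=1$ and $\Xi$ controlled by \eqref{list}.

\subsection{The rough case: the linearized operator}\label{sec:lin}
Assume \eqref{H2}. In Sections \ref{sec:lin} and \ref{sec:exp}, $C$ depends only on $d$, and $\delta$ is small in terms of $d$. Set
$$c:=\frac1{40d}\,,\qquad K:=N^{\frac1{4d}}=N^{10c}\,.$$
For $t\in I_N$, let $\Pi=\Pi_t:=\pi(D/K)$, where $\pi\in C_c^\infty$ is even, $0\leq\pi\leq1$, and $\pi=1$ on the unit ball. We split the linearization at $z$ as $\cv=\cm+\crr$, where
$$\cv h:=\cn'(z)h=2(|z|^2-\si)h+z^2\bar h\,,\qquad\cm h:=4z\,\Pi\re(\bar zh)\,.$$
By \eqref{z} and Lemma \ref{lem:tame}, the variable
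$$\Xi_0:=1+\sup_tt^{\beta+\delta/2}(\|z\|_6+\|z\|_\infty)$$
has bounded moments, and on $L^2$
\begin{equation}\label{crude}
\|\cv(t)\|+\|\cm(t)\|+\|\crr(t)\|\lesssim\Xi_0^2\,t^{-1-3\delta}\,.
\end{equation}
This just fails to be integrable. We will show that $\crr$ is small after averaging in time, and that two successive applications of $\cm$ nearly cancel.

The Fourier transform of $\bar z_kh$ at $\eta$ is $\jb{S_{-t}(e^{-i\eta\cdot x}h),f_k}$. Integrating \eqref{bessel} over $|\eta|\lesssim K$, we find, for deterministic $h$,
\begin{equation}\label{low}
\E\|\Pi(\bar zh)\|_2^2=\sum_k\|\Pi(\bar z_kh)\|_2^2\lesssim N^{1/4}\|h\|_2^2\,.
\end{equation}
Write $\|\cdot\|_N$ for the norm of $L^2(I_N\times\R^d)$. By \eqref{z} and \eqref{low},
\begin{equation}\label{B0}
\sum_k\|z_kS_th\|_N^2\lesssim N^{2\delta}\|h\|_2^2\,,\qquad\sum_k\|\Pi(\bar z_kS_th)\|_N^2\lesssim N^{-3/4}\|h\|_2^2\,.
\end{equation}
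The following smoothing estimates are proved in the appendix.

\begin{lemma}\label{lem:bil}
Let $\Lambda_N:=\{k:N^{1/2}\leq|k|\leq N^2\}$. If $\sum_k\|h_k\|_2^2\leq1$, then
\begin{align}
\Big\|\jb\nabla^{1/2}\sum_{|k|\leq N^2}\bar z_kS_th_k\Big\|_N&\lesssim N^{C\delta}\,,\label{B1}\\
\Big\|\sum_{k\in\Lambda_N}z_kS_th_k\Big\|_N&\lesssim N^{-1/4+C\delta}\,.\label{B2}
\end{align}
\end{lemma}

We also need the noncommutative Khintchine inequality of order two (see \cite{HP}, combined with Gaussian decoupling \cite{dPG}). Let $(A_{kl})$ be a finite family of Hilbert--Schmidt operators, with forms $a_{kl}(h,h')=\jb{A_{kl}h,h'}$. Its four \emph{flattenings} are the operators between spaces of square summable families which are defined by the forms
\begin{equation}\label{flat}
\sum_{k,l}a_{kl}(h_l,h'_k)\,,\quad\sum_{k,l}a_{kl}(h_{kl},h')\,,\quad\sum_{k,l}a_{kl}(h,h'_{kl})\,,\quad\sum_{k,l}a_{kl}(h_k,h'_l)\,.
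\end{equation}
For $2\leq P<\infty$, the operator norms of $\sum(g_k\bar g_l-\mathbf 1_{k=l})A_{kl}$ and $\sum g_kg_lA_{kl}$ are bounded in $L^P(\Omega)$ by $C_P$ times the largest Schatten $P$-norm of a flattening.

\begin{lemma}\label{lem:R}
Let $\rho_N$ be the supremum of $\|\int_IS_{-t}\crr(t)S_t\,dt\|_{L^2\to L^2}$ over the intervals $I\subset I_N$. Then $\rho_N\prec N^{-4c}$.
\end{lemma}

\begin{proof}
\textbf{Step 1: Reductions.} By \eqref{crude}, we may take the endpoints of $I$ in $N^{-2}\Z$. There are polynomially many such intervals, so it suffices to treat a fixed one. Lemma \ref{lem:reg}, with $a=2$ and with $a=6$, gives on $I_N$
\begin{equation}\label{tails}
\Big\|\sum_{|k|<N^{1/2}}g_kz_k\Big\|_\infty\prec N^{\frac14+\delta}\,,\qquad\Big\|\sum_{|k|>N^2}g_kz_k\Big\|_{L^6\cap L^\infty}\prec N^{1-\frac d3+2\delta}\leq N^{2\delta}\,.
\end{equation}
Restricting the sums which define $z$ and $\si$ to $\Lambda_N$ therefore changes the integral by $\prec N^{-1/4+C\delta}$.

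After this restriction, the norm of $\crr(t)\jb x$ is $\prec N^C$. The local smoothing estimate $\|\jb x^{-1}S_th\|_{L^2(\R^{1+d})}\lesssim\|h\|_{H^{-1/2}}$ (see \cite{CS,BK}) shows that input frequencies above $N^{C'}$ contribute $\prec N^{-1}$, for $C'$ large. We discard them. The flattenings below then have Hilbert--Schmidt norm at most a fixed power of $N$. A Schatten $P$-norm is at most $\|\cdot\|^{1-2/P}\|\cdot\|_{HS}^{2/P}$, and $P$ can be taken large. So it is enough to bound the operator norms of the flattenings by $N^{-5c+C\delta}$.

\smallskip\noindent
\textbf{Step 2: Chaos expansion.} Let $h,h'$ now denote free waves. All integrals are over $I\times\R^d$, and all indices lie in $\Lambda_N$. We have
$$\iint(\crr h)\bar h'=2\sum_{k,l}(g_k\bar g_l-\mathbf 1_{k=l})a_{kl}+\sum_{k,l}g_kg_lb_{kl}-2\sum_k\iint z_k\bar h'\,\Pi(\bar z_kh)\,,$$
where
$$a_{kl}=\iint z_k\bar h'\,(1-\Pi)(\bar z_lh)\,,\qquad b_{kl}=\iint z_k\bar h'\,(1-\Pi)(z_l\bar h)-\iint z_l\bar h'\,\Pi(z_k\bar h)\,.$$
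Note that $b_{kl}=b_{lk}$. The corresponding operators are antilinear, and we compose them with complex conjugation. From now on we omit factors $N^{C\delta}$. By \eqref{B0}, the deterministic term is $O(N^{-3/8})$.

\smallskip\noindent
\textbf{Step 3: The flattenings.} Consider the first three forms in \eqref{flat}, for $a_{kl}$ or for the first term of $b_{kl}$. One of the two factors is a sum as in \eqref{B1}, or its conjugate. We put $1-\Pi$ on that factor and gain $K^{-1/2}=N^{-5c}$. The other factor is bounded by \eqref{B1}, or by Cauchy--Schwarz in the remaining index and \eqref{B0}.

For the second term of $b_{kl}$, the first form is at most $\sum_{k,l}\|z_l\bar h'_k\|_N\|\Pi(z_k\bar h_l)\|_N\lesssim N^{-3/8}$, by \eqref{B0}. The second form is at most
$$\sum_l\|\Pi(z_l\bar h')\|_N\Big\|\sum_kz_k\bar h_{kl}\Big\|_N\lesssim N^{-3/8}\,,$$
and the third is symmetric. The fourth form of $b_{kl}$ coincides with the first.

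It remains to treat the fourth form of $a_{kl}$, which equals
$$\iint\Big(\sum_kz_kh_k\Big)\overline{\Big(\sum_lz_lh'_l\Big)}-\sum_{k,l}\iint z_k\bar h'_l\,\Pi(\bar z_lh_k)\,.$$
By \eqref{B2} and \eqref{B0}, it is $O(N^{-1/2}+N^{-3/8})$.
\end{proof}

The cancellation in $\cm$ is deterministic. It is also proved in the appendix.

\begin{lemma}\label{lem:cancel}
Let $V\in L^2$ be real-valued, with $\hat V$ compactly supported. For $t\in I_N$ and $0\leq t'\leq t$,
$$\big\|\Pi\re\big(\bar z(t)\,S_{t-t'}(iVz(t'))\big)\big\|_3\lesssim tK\,\|z(t)\|_6^2\,\big\||\zeta|\hat V(\zeta)\big\|_{L^1_\zeta}\,.$$
\end{lemma}

Put $\bB=\ci\cv$, $\bM=\ci\cm$ and $\bR=\ci\crr$. We apply the lemma with $V=\Pi_{t'}\re(\bar zh)(t')$. Then $\||\zeta|\hat V\|_1\lesssim t'^{-1/4}\|\bar zh(t')\|_2$, because $\frac1{4d}(1+\frac d2)\leq\frac14$. As $K\leq t^{-1/12}$, we obtain
\begin{equation}\label{MM}
\|\cm\bM h(t)\|_2\lesssim t^{11/12}\|z(t)\|_6^3\int_0^tt'^{-1/4}\|\bar zh(t')\|_2\,dt'\,.
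\end{equation}

For $T\leq1$, write $\|h\|_{(\la)}:=\sup_{0<t\leq T}t^{-\la}\|h(t)\|_2$. By Lemma \ref{lem:R}, the variable $\Xi_1:=\Xi_0+\sup_NN^{3c}\rho_N$ has bounded moments.

\begin{proposition}\label{prop:B}
For $\la\geq c/2$, uniformly in $T$,
$$\|(1+\bB+\bB^2)h\|_{(\la-6\delta)}+\|\bB^3h\|_{(\la+2c)}\lesssim\Xi_1^C\|h\|_{(\la)}\,.$$
\end{proposition}

\begin{proof}
By \eqref{crude}, each of $\bB$ and $\bM$ lowers the exponent by at most $3\delta$. By \eqref{MM}, $\bM^2$ raises it by at least $\frac12$. For $I\subset I_N$, Fubini's theorem gives
$$\Big\|\int_IS_{-t}\crr\,\ci F\,dt\Big\|_2\leq\rho_N\int_0^{\sup I}\|F\|_2\,dt\,.$$
Taking $F=\cv h$ and summing over $N$, we see that $\bR\bB$ raises the exponent by $3c-3\delta$. We conclude with the identity $\bB^3=(\bR\bB)\bB+\bM(\bR\bB)+\bM^2\bB$.
\end{proof}

\subsection{The rough case: the expansion}\label{sec:exp}
The first nonlinear terms of the expansion need not be bounded in $L^2$. The next lemma provides a substitute.

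\begin{lemma}\label{lem:near}
Let $y=S_tH(t)$ be tame, with $H(0)=0$. Assume that, for $t',t\in\bar I_N$ and deterministic $h$, the increment $Y=H(t)-H(t')$ satisfies
\begin{equation}\label{near}
\|Y\|_{L^2(\Omega;L^2)}\lesssim N^{C\delta}(N|t-t'|)^{1/2}\,,\qquad|\jb{Y,h}|\prec N^{-4c}\|h\|_2\,.
\end{equation}
Then $[H]_{q,m}\prec t^{3c/d}$, $\|\Gamma y\|_r\prec t^{-C\delta}$ for $r\geq4$, and $\|\bR y\|_2\prec t^c$.
\end{lemma}

\begin{proof}
Taking $h=e^{ik\cdot x}\varphi_\nu$ gives $[Y]_{\infty,-d}\prec N^{-4c}$. Tameness gives $[Y]_{2,m}\prec N$ for every $m$. By interpolation in $m$,
$$[Y]_{\infty,m}\prec N^{-4c}\,,\qquad[Y]_{2,m}\prec N^{C\delta}\,.$$
Since $1-\frac2q\geq\frac1d$, it follows that $[Y]_{q,m}\prec N^{-3c/d}$. Summing the increments proves the first claim.

For $t\in I_N$, split $H(t)=H^\flat+H^\sharp(t)$, with $H^\flat:=H(N^{-d/c})$. Then $[H^\flat]_{q,m}\prec N^{-3}$ and $[H^\sharp]_{2,m}\prec N^{C\delta}$. The second claim follows from Lemma \ref{lem:reg}.

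Finally, consider $\int_IS_{-t}\crr y\,dt$ with $I\subset I_N$. By H\"older's inequality, $H^\flat$ contributes $\prec N^{-1}$. Cut $I$ into $M\sim N^{8c/3}$ equal intervals and freeze $H^\sharp$ on each of them. By Lemma \ref{lem:R}, \eqref{crude} and \eqref{near}, the contribution of $H^\sharp$ is
$$\prec N^{C\delta}\big(MN^{-4c}+M^{-1/2}\big)\lesssim N^{-c}\,.$$
It remains to sum over $N$.
\end{proof}

\begin{lemma}\label{lem:v}
The fields $v:=\ci\cn(z)$ and $\bM v$ satisfy the assumptions of Lemma \ref{lem:near}.
\end{lemma}

\begin{proof}
Let $I=[t',t]\subset\bar I_N$. The field $v$ is tame by Lemma \ref{lem:tame}. By \eqref{tails}, the indices $|k|>N^2$ contribute $\prec|I|N^{1+C\delta}$ to $\|Y\|_2$. The rest of $Y$ lies in the third Wiener chaos. By the dual form of \eqref{B1}, its second moment is at most a constant times
$$\sum_{|j|,|k|,|l|\leq N^2}\Big\|\int_IS_{-t}(z_j\bar z_kz_l)\,dt\Big\|_2^2\lesssim N^{C\delta}\int_I\sum_{k,l}\|\bar z_kz_l\|_{H^{-1/2}}^2\,dt\,.$$
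Put $n=l-k$. The product $\bar z_kz_l$ is $e^{in\cdot x}$ times a product of two Schwartz bumps at distance $2t|n|$. Hence
$$\|\bar z_kz_l\|_{H^{-1/2}}^2\lesssim(\jb k\jb l)^{1-d+2\delta}\jb n^{-1}\jb{n/N}^{-2}\,.$$
As $d\geq3$, the sum over $k,l$ is $\lesssim\sum_n\jb n^{1-d+4\delta}\jb{n/N}^{-2}\lesssim N^{1+4\delta}$. This proves the first bound in \eqref{near}.

The differential of $Y$ with respect to $\phi$ is $-i\mu\cv_I$, where $\cv_I=\int_IS_{-t}\cv S_t\,dt$ is symmetric for $\re\jb{\cdot,\cdot}$. Since $Y$ is centered, the Poincar\'e inequality and \eqref{bessel} give
$$\E|\re\jb{Y,h}|^2\lesssim\E\|\cv_I(ih)\|_2^2\,.$$
By Lemma \ref{lem:R} and \eqref{low}, $\|\cv_I(ih)\|_2\prec(N^{-4c}+N^{-3/8+\delta})\|h\|_2$. Using this for $h$ and $ih$ proves the second bound in \eqref{near}.

We now know that $\|\Gamma v\|_r\prec t^{-C\delta}$ for $r\geq4$. Thus $\bM v$ is tame, and
\begin{equation}\label{zv}
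\|\bar zv\|_2\prec t^{-1/2-C\delta}\,,\qquad\|\cm v\|_2\prec t^{-1-C\delta}\,.
\end{equation}
This gives the first bound in \eqref{near} for $\bM v$. The second follows from \eqref{low}, because
$$|\jb{\cm v,S_th}|\leq4\|\bar zv\|_2\|\Pi(\bar zS_th)\|_2\prec N^{5/8+C\delta}\|h\|_2\,.\qedhere$$
\end{proof}

Set $y:=v+\bM v$ and $\cq(h):=\ci(2z|h|^2+\bar zh^2+|h|^2h)$. The defect of $z+y+w$ in the integral equation is
$$\mathcal D(w):=\ci\cn(z+y+w)-y-w=\bR y+\bM^2v+\bB w+\cq(y+w)-w\,.$$
For $\la>0$, let $\ce_\la$ be the class of tame fields $h$ with $\|h\|_2\prec t^\la$. By Lemma \ref{lem:tame}, such a field satisfies $\|\Gamma h\|_r\prec t^\la$ for all $r\geq2$, and all the Duhamel integrals below are tame.

By Lemma \ref{lem:near}, \eqref{MM} and \eqref{zv}, we have $\mathcal D(0)\in\ce_c$. Suppose that $w\in\ce_{c/2}$ and $\mathcal D(w)\in\ce_\la$, with $\la\geq c$. Let $h=(1+\bB+\bB^2)\mathcal D(w)$. By Proposition \ref{prop:B}, $h\in\ce_{\la-6\delta}\subset\ce_{c/2}$, and
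$$\mathcal D(w+h)=\bB^3\mathcal D(w)+\big(\cq(y+w+h)-\cq(y+w)\big)\in\ce_{\la+c}\,.$$
Indeed, the integrand of the last difference is $\prec t^{-1/2-C\delta+\la}$ in $L^2$.

After finitely many steps, we obtain $w\in\ce_{c/2}$ with $\mathcal D(w)\in\ce_{2L+2}$. Define
$$U:=z+y+w+\mathcal D(w)=z+\ci\cn(z+y+w)\,.$$
Its error is $e=\mu\big(\cn(U-\mathcal D(w))-\cn(U)\big)$. By Lemma \ref{lem:tame}, Lemma \ref{lem:near} and \eqref{Hs}, the variables \eqref{list} again have bounded moments. So does $\Xi_2:=\Xi_1+\sup_tt^{1/8}\|U-z\|_\infty$.

Let us check \eqref{app2}. We have $\cn'(U)=\cv+\mathcal W$, with $\|\mathcal W(t)\|\lesssim\Xi_2^2t^{-3/4}$. Let $h(t)=\mathcal U(t,t')f$ and $h_0(t)=S_{t-t'}f$, both extended by zero for $t<t'$. Then $h=h_0+\bB h+\ci\mathcal Wh$, and so
$$h=(1+\bB+\bB^2)(h_0+\ci\mathcal Wh)+\bB^3h\,.$$
Since $\|\ci\mathcal Wh\|_{(3/4)}\lesssim\Xi_2^2\|h\|_{(1/2)}$, Proposition \ref{prop:B} gives
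$$\|h\|_{(1/2)}\lesssim\Xi_2^C\big(\|h_0\|_{(1)}+T^c\|h\|_{(1/2)}\big)\,.$$
The left-hand side is finite, and $\|h_0\|_{(1)}\leq\|f\|_2/t'$. Taking $T=T_0$ small proves \eqref{app2}. Thus $U$ is an approximate solution, with $\Xi$ and $T_0$ controlled by $\Xi_2$ and \eqref{list}.

\subsection{Proof of Proposition \ref{prop:sto}}\label{sec:limit}
Let $\chi=(\chi_k)$ satisfy \eqref{data}, let $\chi^n$ be its truncation to $|k|\leq2^n$, and put $\ep_0=\frac d2+s-\alpha>0$. The preceding bounds hold uniformly for the families
$$\chi^n+\vartheta\,2^{\ep_0n}(\chi^{n+1}-\chi^n)\,,\qquad n\geq0\,,\quad0\leq\vartheta\leq1\,.$$
The objects $z,\si,U,e$ and $\crr$ are polynomials in $\vartheta$ of bounded degree. Each quantity in \eqref{app1} and \eqref{list}, and each supremum in the definition of $\Xi_2$, is a seminorm $\|\cdot\|$ of such a polynomial $\mathcal O(\vartheta)$. In each case $\E\|\mathcal O(\vartheta)\|\lesssim1$ on $[0,1]$.

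By Lagrange interpolation, the coefficients of $\mathcal O$ obey the same bound. Therefore
$$\E\|\mathcal O(2^{-\ep_0n})-\mathcal O(0)\|\lesssim2^{-\ep_0n}\,.$$
This is the difference between the objects built from $\chi^{n+1}$ and $\chi^n$. Hence all these objects converge almost surely, and in particular $\Xi$ and $T_0$ can be chosen independently of $n$. The identity defining $e$ passes to the limit in distributions. The bound \eqref{app2} passes to the limit because $\cn'(U^n)$ converges uniformly on $[t',T_0]$. \qed

\subsection{Proof of Proposition \ref{prop:div}}
Write $p=2j+1$ and let $X_n$ be the scalar product in the statement. By Wick's formula,
$$|\E[\bar g_0X_n]|=(j+1)!\int_0^t\int_{\R^d}(\si^n)^j|S_{t'}\rho|^2\,dx\,dt'\,.$$
Choose a ball $B$ on which $|S_{t'}\rho|\gtrsim1$ for small $t'$. For $x\in B$, there are $\gtrsim t'^{-d}$ indices $k$ with $x-2t'k\in B$, and they satisfy $\jb k\lesssim1/t'$. Since $\jb k^{-2s-d}\geq\jb k^{1/j-d}$, formula \eqref{sigma} gives $\si^j\gtrsim1/t'$ on $B$. By monotone convergence, $\|X_n\|_{L^2(\Omega)}\to\infty$. We conclude with the Carbery--Wright inequality \cite{CW}: a Gaussian polynomial $X\neq0$ of degree $p$ satisfies $\mathbb P(|X|\leq\ep\|X\|_{L^2(\Omega)})\lesssim_p\ep^{1/p}$. \qed

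\section{Deterministic analysis near the initial time}\label{sec:local}

In this section, $U$ is a fixed $(\Xi,T_0)$-approximate solution, and constants may depend on $\Xi$. We look for $u=U+R$, that is,
\begin{equation}\label{eqR}
(i\partial_t+\Delta)R=\mu\cn'(U)R+\mu Q(R)-e\,,
\end{equation}
where $Q(R):=\cn(U+R)-\cn(U)-\cn'(U)R$.

\subsection{Products and the linearized flow}
Multiply by $e^{-i|x|^2/4t}$ and rescale $x$ by $t$. Up to constants, this turns $|\cdot|_2$ into $t^{d/2}\|\cdot\|_{H^d}$ and $|\cdot|_\infty$ into $\|\cdot\|_{W^{d,\infty}}$. Since $H^d$ is an algebra embedded in $L^\infty$, we get $\|R\|_\infty\lesssim t^{-d/2}|R|_2$ and, for $|R|_2,|\tilde R|_2\leq1$,
\begin{equation}\label{Q}
|Q(R)-Q(\tilde R)|_2\lesssim t^{-dp}\big(|R|_2+|\tilde R|_2\big)|R-\tilde R|_2\,.
\end{equation}

Let $h=\mathcal U(t,t')f$. By \eqref{leibniz}, $(iJ)^\gamma h$ solves the same linear equation as $h$, with a source bounded in $L^2$ by a constant times $t'^{-(p-1)}\sum_{|\gamma'|<|\gamma|}\|J^{\gamma'}h\|_2$. By \eqref{app2} and induction on $|\gamma|$,
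\begin{equation}\label{prop}
|\mathcal U(t,t')f|_2\lesssim t'^{-1-dp}|f|_2\,,
\end{equation}
where the norm of $f$ is taken at time $t'$.

\subsection{Proof of Theorem \ref{thm:local}}
On the set of continuous $R$ with $|R|_2\leq t^L$ on $(0,T]$, consider
$$\Phi(R)(t):=\int_0^t\mathcal U(t,t')\big[ie-i\mu Q(R)\big](t')\,dt'\,.$$
By \eqref{app1}, \eqref{Q} and \eqref{prop},
$$|\Phi(R)|_2\lesssim t^{2L-2dp}=t^{L+2}\,,\qquad|\Phi(R)-\Phi(\tilde R)|_2\lesssim t^{L+2}\sup_{t'\leq t}t'^{-L}|R-\tilde R|_2\,.$$
Thus $\Phi$ is a contraction for some $T$ depending only on $\Xi$ and $T_0$, and its fixed point solves \eqref{eqR}.

Conversely, let $R$ solve \eqref{eqR} with $|R|_2=O(t^L)$. By \eqref{prop}, $\mathcal U(t,t')R(t')\to0$ as $t'\to0$, so $R=\Phi(R)$. Then $|R|_2=O(t^{L+2})$, and $R$ agrees with the fixed point near $t=0$. It agrees with it afterwards by Gronwall's lemma in $L^2$. This proves $(i)$.

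The same construction gives remainders $R^n$ on the same interval. The function $U^n+R^n$ is bounded in $L^2\cap L^\infty$ on $[0,T]$ and solves the truncated problem. By uniqueness in this class it coincides with $u^n$, which remains smooth as long as it is bounded.

Let $\ep_n\to0$ be the distance in Proposition \ref{prop:sto}$(ii)$. The difference $R-R^n$ solves the linearized equation at $U$, with a source bounded in $L^2$ by a constant times $t^{L-dp}(\ep_n+\|R-R^n\|_2)$. By \eqref{app2} and Gronwall's lemma, $\sup_{t\leq T}\|R-R^n\|_2\lesssim\ep_n$. Together with Proposition \ref{prop:sto}$(i)$, this proves $(ii)$. \qed

\section{Deterministic analysis for large times}\label{sec:global}

We now assume that $\mu=1$ and $(d-2)(p-1)\leq4$. In general, $u$ has infinite mass and infinite energy. However, the local regularity gained at positive times gives access to a finite energy in other variables.

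\subsection{The pseudo-conformal transform}
Set $\tau=-\frac1{4t}$ and
$$u(t,x)=(2t)^{-d/2}e^{i|x|^2/4t}\,\tilde u\Big(\tau,\frac x{2t}\Big)\,.$$
Then
\begin{equation}\label{profile}
S_{-\tau}\tilde u(\tau)=(2\pi i)^{-d/2}\mathcal F(S_{-t}u(t))\,,
\end{equation}
and the equation becomes
$$(i\partial_\tau+\Delta)\tilde u=b(\tau)F(\tilde u)+V\tilde u\,,\qquad F(\tilde u)=|\tilde u|^{p-1}\tilde u\,,\quad b(\tau)=|2\tau|^{\frac{d(p-1)}2-2}\,.$$
Under \eqref{H1}, $V=0$. Under \eqref{H2}, $V(\tau,\xi)=-2(2\pi)^{-d}b(\tau)\sum_k|S_\tau\hat\chi_k(\xi-k)|^2$.

Let $\tau_0$ correspond to $t=T/2$. On $[\tau_0,0]$, the function $b$ is Lipschitz and nonincreasing, and the real potential $V$ is bounded in $W^{1,4}\cap W^{1,\infty}$.

By Proposition \ref{prop:sto}$(iii)$, $\tilde U(\tau_0)\in W^{m,4}$ for every $m$. For $m$ large, the kernel of $\jb\nabla^{-m}S_\tau$ is integrable, locally uniformly in $\tau$. Hence $\ell:=S_{\tau-\tau_0}\tilde U(\tau_0)$ is bounded on $[\tau_0,0]$ in every $W^{m,r}$ with $r\geq4$. The function $w=\tilde u-\ell$ solves
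\begin{equation}\label{eqw}
(i\partial_\tau+\Delta)w=bF(w+\ell)+V(w+\ell)\,,\qquad w(\tau_0)=\tilde R(\tau_0)\in H^1\,.
\end{equation}

\subsection{Proof of Theorem \ref{thm:global}}
Let $\mathrm S^1(I)$ and $\mathrm N^1(I)$ be the Strichartz space and the dual Strichartz space at the $H^1$ level. The right-hand side of \eqref{eqw} consists of $bF(w)$, a source in $L^\infty H^1$, and monomials in $(w,\bar w)$ of degree $1\leq j<p$ with coefficients in $L^\infty W^{1,\infty}$. On bounded intervals, a monomial of degree $j$ has $\mathrm N^1(I)$ norm $\lesssim|I|^\theta\|w\|_{\mathrm S^1(I)}^j$. Here $\theta>0$ if $(d-2)(j-1)<4$, and $\theta=0$ in case of equality (see \cite[Chapter 4]{Caz}).

Consequently, \eqref{eqw} has a unique maximal solution in $\mathrm S^1_{\mathrm{loc}}$, which continues as long as its $\mathrm S^1$ norm is finite. It extends the solution of Theorem \ref{thm:local}, for which the right-hand side of \eqref{eqw} is bounded in $H^1$.

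\smallskip\noindent
\textbf{Step 1: Energy bound.} Let $E=\frac12\|w\|_{H^1}^2+\frac b{p+1}\|\tilde u\|_{p+1}^{p+1}$. After the usual regularization, \eqref{eqw} gives
\begin{align*}
E'={}&\frac{b'}{p+1}\|\tilde u\|_{p+1}^{p+1}+b\re\jb{F(\tilde u),i\Delta\ell}-b\im\jb{F(\tilde u),\ell}\\
&+\im\jb{\nabla(V\tilde u),\nabla w}+\im\jb{V\tilde u,w}\,.
\end{align*}
The first term is nonpositive. The next two are $\lesssim b\|\tilde u\|_{p+1}^p$, since $p+1\geq4$. The last two are $\lesssim1+\|w\|_{H^1}^2$. Hence $E'\lesssim1+E$, and $w$ is bounded in $H^1$ on its interval of existence within $[\tau_0,0]$.

\smallskip\noindent
\textbf{Step 2: Continuation.} If $(d-2)(p-1)<4$, the local existence time depends only on $\|w\|_{H^1}$, so $w$ reaches $\tau=0$.

Otherwise $(d,p)$ is $(3,5)$ or $(4,3)$. We then use the global bounds and the stability theory of \cite{CKSTT,RV} (see also \cite{TVZ}), in the following form. For every $A$, there are $\ep(A)>0$ and $C(A)$ such that, if $w\in\mathrm S^1(I)$ solves $(i\partial_\tau+\Delta)w=b_0F(w)+f$ with
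$$0\leq b_0\leq A\,,\qquad\|w\|_{L^\infty H^1}\leq A\,,\qquad\|f\|_{\mathrm N^1(I)}\leq\ep(A)\,,$$
then $\|w\|_{\mathrm S^1(I)}\leq C(A)$. To get uniformity in the constant $b_0$, apply the cited results to $b_0^{1/(p-1)}w$, and then Strichartz estimates to $w$.

Take $b_0=b(\inf I)$. Since $b$ is Lipschitz, $\|f\|_{\mathrm N^1(I)}\lesssim|I|^\theta(1+\|w\|_{\mathrm S^1(I)})^p$ for some $\theta>0$. A continuity argument bounds $w$ in $\mathrm S^1$ on all intervals of a fixed length. So $w$ reaches $\tau=0$ in this case too.

\smallskip\noindent
\textbf{Step 3: Conclusion.} We have $w\in C([\tau_0,0];H^1)$, while $S_{-\tau}\ell$ is constant. By \eqref{profile}, $S_{-t}u(t)-S_{-T/2}u(T/2)$ is continuous in $L^2$ on $[T/2,\infty)$ and has a limit in $L^2$ as $t\to\infty$. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:bil}}
Take $\varrho=1$ for \eqref{B1} and $\varrho=N^{1/2}$ for \eqref{B2}, and put
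$$m(\xi):=N^{6\delta}(\varrho+|\xi|)^{1-d-\delta}\,,\qquad G(\xi,\zeta):=\sum_k|\hat f_k(\xi)||\hat h_k(\zeta)|\,,$$
where the sum runs over the indices under consideration. For these indices, $|\hat f_k(\xi)|\lesssim m(\xi)^{1/2}\jb{\xi-k}^{-2d}$. Hence $\iint G^2/m\,d\xi\,d\zeta\lesssim1$. Moreover, the integral of $m$ over any hyperplane or sphere is $O(N^{6\delta})$.

Let $\delta_0$ be the Dirac mass. The space-time Fourier transform of $\sum\bar z_kS_th_k$ at $(\omega,\eta)$ is bounded by a constant times
$$\int G(\xi,\xi+\eta)\,\delta_0\big(\omega+|\xi+\eta|^2-|\xi|^2\big)\,d\xi\,.$$
This is an integral over a hyperplane, with density $(2|\eta|)^{-1}$. By Cauchy--Schwarz, its square is
$$\lesssim\frac{N^{6\delta}}{|\eta|}\int\frac{G(\xi,\xi+\eta)^2}{m(\xi)}\,\delta_0\big(\omega+|\xi+\eta|^2-|\xi|^2\big)\,d\xi\,.$$
Multiplying by $|\eta|$ and integrating in $(\omega,\eta)$ gives \eqref{B1} with $|\nabla|^{1/2}$ in place of $\jb\nabla^{1/2}$. The low frequencies are controlled by $\|\sum\bar z_kS_th_k\|_N^2\leq\int_{I_N}\|\si\|_\infty\lesssim N^{2\delta}$.

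For \eqref{B2}, the constraint is $\omega+|\xi|^2+|\eta-\xi|^2=0$. It defines a sphere, of radius $r$ say, with density $(4r)^{-1}$. The integral of $m$ against this measure is
$$\lesssim N^{6\delta}\min\big(r^{-1},r^{d-2}\varrho^{1-d}\big)\leq N^{6\delta-1/2}\,,$$
and we conclude in the same way. \qed

\subsection{Proof of Lemma \ref{lem:cancel}}
Let $r=t-t'$ and
$$W_\zeta(x):=e^{i\zeta\cdot x}\,\bar z(t,x+r\zeta)\,z(t,x-r\zeta)\,.$$
Galilean invariance gives $S_r(e^{i\zeta\cdot x}z(t'))=e^{i\zeta\cdot x-ir|\zeta|^2}z(t,x-2r\zeta)$. Therefore
$$\bar z(t)\,S_r(iVz(t'))=\frac i{(2\pi)^d}\int\hat V(\zeta)\,W_\zeta(x-r\zeta)\,d\zeta\,.$$
Since $W_{-\zeta}=\overline{W_\zeta}$ and $V$ is real, $\int\hat V(\zeta)W_\zeta(x)\,d\zeta$ is real. We may thus replace $W_\zeta(x-r\zeta)$ with $W_\zeta(x-r\zeta)-W_\zeta(x)$ without changing the real part above. By Bernstein's inequality,
$$\big\|\Pi\big(W_\zeta(\cdot-r\zeta)-W_\zeta\big)\big\|_3\lesssim Kr|\zeta|\,\|z(t)\|_6^2\,,$$
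and the lemma follows by integration in $\zeta$. \qed

\end{document}
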